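# Every periodic solution of the Hou–Luo model with nonconstant temperature blows up

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly which smooth periodic solutions of the Hou–Luo model are global. If the temperature is constant, the solution is global. In every other case the vorticity blows up in finite time, both forward and backward. No symmetry, sign or size condition is needed. The total lifespan is at most $33M^{-1/2}$, where $M$ is the mean of $|\theta_0'|$, whatever the initial vorticity. The same dichotomy holds for a general class of boundary-layer Biot–Savart laws. We also prove the vorticity continuation criterion left open by Choi, Hou, Kiselev, Luo, Šverák and Yao. On the line, we prove blowup without symmetry, and show that symmetric solutions can blow up while remaining regular near the hyperbolic point.

## 1. Introduction

The Hou–Luo model [1] is the system

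$$\omega_t+u\omega_x=\theta_x,\qquad \theta_t+u\theta_x=0, \tag{1}$$

with $u_x=H\omega$, where $He^{ikx}=-i\,\mathrm{sgn}(k)e^{ikx}$. It models the 3D axisymmetric Euler equations and the 2D Boussinesq equations at a solid wall. We call $\theta$ the temperature. In the Euler setting it is the square of the swirl.

Hoang and Radosz [2] asked what the intrinsic blowup mechanism of such systems is, and what can be controlled up to the blowup time. They obtained power-law bounds for prepared data in a simplified model, and proposed (1) for future work. We study (1) itself, for arbitrary periodic data.

### Previous results

Choi, Hou, Kiselev, Luo, Šverák and Yao [3] proved blowup for data with $\omega_0$ and $\theta_0'$ odd and nonnegative on a half period or half-line. Do, Kiselev and Xu [4] extended this, within the same symmetry and sign class, to more accurate Biot–Savart kernels.

Chen, Hou and Huang [5] proved stable, asymptotically self-similar blowup with computer assistance. Huang, Qin, Wang and Wei [6] constructed an exact profile analytically. Huang and Li [7] then gave an analytic proof of its finite-codimensional stability. For the Boussinesq and Euler equations with boundary, Chen and Hou [8] proved blowup near an approximate self-similar profile.

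To our knowledge, all previous blowup theorems for the Hou–Luo model assume odd symmetry and use the hyperbolic stagnation point that it creates. Chen, Huang and Li [9] recently observed numerically that degenerate data can first blow up away from that point.

### New results

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$, and let $\langle f\rangle$ be the mean over $\mathbb T$. A two-dimensional vorticity $\omega(x)\chi(y)$ induces on the wall $y=0$, up to an additive constant, the velocity

$$\hat u(k)=-\mu(|k|)\hat\omega(k)\ \ (k\ne0),\qquad \hat u(0)=0,\qquad \mu(p)=\int_0^\infty\chi(y)e^{-py}\,dy. \tag{2}$$

We allow any bounded measurable $\chi\ge0$ that has a positive lower bound on some interval $(0,h)$. The Hou–Luo model is $\chi\equiv1$. The finite-depth kernel of [3, 4] is $\chi=\mathbf 1_{(0,h)}$.

On $\mathbb R$ we consider only the Hou–Luo law $u=\frac1\pi\log|\cdot|*\omega$, and "smooth" means $\omega,\theta_x\in C_c^\infty$. In both settings $(T_-,T_+)\ni0$ is the maximal interval of existence of the smooth solution.

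**Theorem 1 (complete dichotomy).** Let $\omega_0,\theta_0\in C^\infty(\mathbb T)$ be arbitrary, let $(\omega,\theta)$ solve (1)–(2), and put $M=\langle|\theta_0'|\rangle$.

(a) If $M=0$, the solution is global.

(b) If $M>0$, then

$$T_+-T_-\le C_\chi M^{-1/2},\qquad \int_{T_-}^0\|\omega\|_\infty\,dt=\int_0^{T_+}\|\omega\|_\infty\,dt=\infty .$$

The constant depends only on $\chi$. For the Hou–Luo model one can take $C_\chi=33$.

(c) Normalize $M=1$. Put $\kappa(\tau)=\tau^{-1}\log(e+\tau^{-1})$ and $N(t)=\langle|\theta_x|(|\omega|+|H\omega|)\rangle$. Then for $T_-<s<t<T_+$,

$$\int_s^t\langle\theta_x^2\rangle\,dt'+|N(t)-N(s)|\le C_\chi'\,\big[\kappa(s-T_-)+\kappa(T_+-t)\big].$$

The system is invariant under

$$(\omega,\theta)(x,t)\mapsto(\sigma\omega,\sigma^2\theta)(x,\sigma t),\qquad \sigma\neq0. \tag{3}$$

Hence the power $M^{-1/2}$ is sharp. Part (a) is known for the Hou–Luo law [3].

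Part (c) controls every solution up to its blowup time, with a constant independent of the data. By dimensional analysis, a unit temperature front of width $\ell$ with the Hoang–Radosz scaling $\omega\sim\ell^{-1/2}$ has $\ell\sim(T_+-t)^2$. This is the rate allowed by (c), up to the logarithm.

The divergence of the vorticity integrals follows from the next theorem. It answers a question posed in [3, §2.1].

**Theorem 2 (vorticity criterion).** On $\mathbb T$ or $\mathbb R$, if $T_+<\infty$, then $\int_0^{T_+}\|\omega\|_\infty\,dt=\infty$.

**Theorem 3 (the line, without symmetry).** Let the data on $\mathbb R$ be smooth, with $\theta_0$ nonconstant. Suppose that for some $x_0$,

$$(x-x_0)\,\omega_0(x)\ge0,\qquad (x-x_0)\,\theta_0'(x)\ge0\qquad\text{for all }x.$$

Then $T_+<\infty$. In particular, all smooth data with $\omega_0\ge0$, $\theta_0'\ge0$ and $\theta_0'\not\equiv0$ blow up.

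The last theorem concerns the classical symmetric configuration, with data vanishing near the origin as in [2].

**Theorem 4 (blowup away from the hyperbolic point).** Let $d\ge3$ and $\omega_0=0$. Let $\theta_0$ be smooth and even on $\mathbb R$, nondecreasing on $[0,\infty)$, equal to $0$ on $[0,d]$ and to $1$ on $[d+1,\infty)$. There is an absolute constant $C$ such that $T_+\le C\log d$ and

$$\omega(x,t)=\theta(x,t)=0\qquad\text{for }|x|\le d-C\log^3d,\quad 0\le t<T_+ .$$

For large $d$, all spatial derivatives of $u$ stay bounded on $|x|\le d/4$ up to time $T_+$.

Thus the off-origin blowup observed in [9] does occur. We do not prove that it is self-similar, and we do not identify blowup profiles in any of these theorems. General sign-changing data on $\mathbb R$ are not covered.

### The mechanism

The measure $|\theta_x|\,dx$ is carried by the flow. We show that

$$Q=\big\langle 2\theta_x\omega-|\theta_x|H\omega\big\rangle$$

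is increasing for every periodic solution. When $M=1$, it satisfies $Q'\ge1$ and $Q^2\lesssim Q'\log(2Q')$. No function can satisfy both inequalities for long. The key is that the commutator in the equation for $H\omega$ is exactly a Littlewood–Paley square function of $\omega$. It therefore controls $Q$, at the cost of the entropy of $|\theta_x|$.

Several ingredients have precedents.

- Pointwise positivity of this commutator was used for other equations by Castro and Córdoba [10], Silvestre and Vicol [11], and Bauer, Kolev and Preston [12]. Preston and Washabaugh [13] used it to prove blowup of all nontrivial solutions of the Wunsch equation.
- Entropy and the pairing of $\theta_x$ with $\omega$ were used in [3] for the simpler Choi–Kiselev–Yao model. It is noted there that the argument does not apply directly to the Hou–Luo model.
- Lemma 6 below is a dual form of the sub-Gaussian square-function estimates going back to Chang, Wilson and Wolff [14].

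## 2. Preliminaries

Write $\rho=\theta_x$, $\rho_\pm=\max(\pm\rho,0)$ and $D_t=\partial_t+u\partial_x$. Let $X(a,t)$ be the flow of $u$ with $X(a,0)=a$, and let $J=X_a>0$. Since $\rho_t+(u\rho)_x=0$,

$$\rho(X,t)\,J=\rho_0,\qquad \partial_t\log J=u_x(X,t),\qquad \partial_t[\omega(X,t)]=\rho_0/J. \tag{4}$$

Changing variables, for $f\in\{\rho,\rho_+,\rho_-,|\rho|\}$ and smooth $g$ we get

$$\frac d{dt}\int fg\,dx=\int f\,D_tg\,dx. \tag{5}$$

Applying $H$ to the vorticity equation gives

$$D_t\omega=\rho,\qquad D_tH\omega=H\rho-B,\qquad B:=H(u\omega_x)-uH\omega_x. \tag{6}$$

We use the standard local theory ([3, §2.1], [4, Proposition 2.1]). Smooth data have a unique local smooth solution, and

$$T_+<\infty\quad\Longrightarrow\quad\int_0^{T_+}\|u_x\|_\infty\,dt=\infty. \tag{7}$$

The usual energy proof covers all the laws considered here. Indeed, $\omega\mapsto u_x$ is a bounded Fourier multiplier, so $E_k=\|\omega\|_{H^k}^2+\|\rho\|_{H^k}^2$ satisfies

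$$|E_k'|\le C_k\big(1+\|u_x\|_\infty+\|\omega\|_\infty+\|\rho\|_\infty\big)E_k .$$

By (4), $\int\|u_x\|_\infty dt$ controls the other two supremum norms.

For a function $f(x)$, we write $f(x,y)$, $y>0$, for its Poisson extension. Thus $e^{ikx}$ extends to $e^{ikx-|k|y}$. In any expression containing $\nabla=(\partial_x,\partial_y)$, all functions are understood to be extended. The extensions of $\omega$ and $H\omega$ are harmonic conjugates, so for real $\alpha,\beta$,

$$|\nabla(\alpha\omega+\beta H\omega)|^2=(\alpha^2+\beta^2)|\nabla\omega|^2. \tag{8}$$

## 3. The commutator and the entropy

Put $w(y)=\int_0^y\chi(2s)\,ds$. Then $w(y)\ge c_\chi\min(y,1)$ with $c_\chi>0$. For the Hou–Luo model, $w(y)=y$.

**Lemma 5.** For real $\omega\in C^\infty(\mathbb T)$ and $f\in C(\mathbb T)$,

$$\langle fB\rangle=2\int_0^\infty w(y)\,\big\langle f|\nabla\omega|^2\big\rangle\,dy. \tag{9}$$

In particular, $B\ge0$ everywhere.

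*Proof.* Neither side depends on the mean of $\omega$, so write $\omega=\sum_{k\ne0}c_ke^{ikx}$. By (2),

$$B=\sum_{j,k\neq0}k\,\mu(|j|)\,\big(\mathrm{sgn}\,k-\mathrm{sgn}(j+k)\big)\,c_jc_k\,e^{i(j+k)x}.$$

The multiplier vanishes unless $j$ and $k$ have opposite signs and $|j|\ge|k|$. In that case it equals $2|k|\mu(|j|)$ if $|j|>|k|$, and $|k|\mu(|k|)$ if $j=-k$. Grouping the pairs $(p,-q)$ and $(-q,p)$ gives

$$B=2\sum_{p,q\ge1}\min(p,q)\,\mu(\max(p,q))\,c_p\overline{c_q}\,e^{i(p-q)x}. \tag{10}$$

On the other hand,

$$|\nabla\omega|^2=4\sum_{p,q\ge1}pq\,c_p\overline{c_q}\,e^{i(p-q)x}e^{-(p+q)y}.$$

Take $f=e^{-inx}$, whose extension is $e^{-inx-|n|y}$. Only the terms with $p-q=n$ survive the average. For these, $p+q+|n|=2r$, where $r=\max(p,q)$. Integration by parts gives $\int_0^\infty we^{-2ry}dy=\mu(r)/(4r)$. The right side of (9) is therefore

$$2\sum_{p-q=n}\frac{pq}{r}\,\mu(r)\,c_p\overline{c_q}.$$

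Since $pq/r=\min(p,q)$, this equals $\langle fB\rangle$ by (10). The general case follows by linearity and uniform approximation. Finally, the right side of (9) is nonnegative for every $f\ge0$, so $B\ge0$. ∎

For $f\ge0$ with $\langle f\rangle>0$, define $\operatorname{Ent}f=\langle f\log(f/\langle f\rangle)\rangle$.

**Lemma 6.** Let $f\in C(\mathbb T)$ be nonnegative with $m=\langle f\rangle>0$, and let $g=\alpha(\omega-\langle\omega\rangle)+\beta H\omega$. For the Hou–Luo law,

$$\langle fg\rangle^2\le2(\alpha^2+\beta^2)\,\operatorname{Ent}f\;\langle fB\rangle. \tag{11}$$

For general $\chi$, the same holds with $\operatorname{Ent}f$ replaced by $C(\chi)(\operatorname{Ent}f+m)$.

*Proof.* The extension of $f$ is positive for $y>0$. Put

$$\eta(y)=\big\langle f(\cdot,y)\log f(\cdot,y)\big\rangle,\qquad I(y)=\big\langle|\nabla f|^2/f\big\rangle .$$

Since $f$ is harmonic, $\Delta(f\log f)=|\nabla f|^2/f$, and hence $\eta''=I$. As $y\to\infty$, we have $\eta\to m\log m$ and $\eta'\to0$ exponentially. Thus

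$$\int_\varepsilon^\infty(y-\varepsilon)I\,dy=\eta(\varepsilon)-m\log m .$$

Letting $\varepsilon\downarrow0$ gives

$$\int_0^\infty yI(y)\,dy=\operatorname{Ent}f. \tag{12}$$

Because $\langle g\rangle=0$, Parseval's identity gives $\langle fg\rangle=2\int_0^\infty y\langle\nabla f\cdot\nabla g\rangle\,dy$. By Cauchy–Schwarz, (8) and Lemma 5,

$$\langle fg\rangle^2\le\Big(2\int_0^\infty\frac{y^2}{w}I\,dy\Big)\Big(2\int_0^\infty w\langle f|\nabla g|^2\rangle\,dy\Big)=2(\alpha^2+\beta^2)\langle fB\rangle\int_0^\infty\frac{y^2}{w}I\,dy .$$

If $w=y$, then (12) gives (11).

For general $\chi$, we have $y^2/w\le y/c_\chi$ on $(0,1)$, where (12) again applies. For $y\ge1$, the Poisson kernel gives $f\ge cm$ and $|\nabla f|\le Cme^{-y}$. Hence $I\le Cme^{-2y}$ there, and this range contributes at most $C(\chi)m$. ∎

## 4. Proof of Theorem 1

We use Theorem 2, which is proved independently in Section 5. By (3) with $\sigma=-1$, it also applies at $T_-$.

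If $M=0$, then $\omega$ is transported and $\|\omega\|_\infty$ is constant. Theorem 2 gives (a).

Now let $M>0$. By (3) we may assume $M=1$. Since $\langle\rho\rangle=0$, (5) gives $\langle\rho_+\rangle=\langle\rho_-\rangle=\frac12$ at all times. Define

$$Q=\langle2\rho\omega-|\rho|H\omega\rangle,\qquad Z=\langle\rho^2\rangle,\qquad G=\langle|\rho|B\rangle .$$

Then $Z\ge\langle|\rho|\rangle^2=1$ and $G\ge0$. By (4), $Q$ is smooth in time.

**Step 1: monotonicity.** By (5) and (6),

$$Q'=2Z-\langle|\rho|H\rho\rangle+G .$$

Since $H$ is a contraction on $L^2$, we have $\langle|\rho|\,|H\rho|\rangle\le Z$. Therefore

$$Q'\ge Z+G\ge1. \tag{13}$$

**Step 2: $Q'$ controls $Q$.** Write $Q=\langle\rho_+g_+\rangle+\langle\rho_-g_-\rangle$, where $g_\pm=\pm2(\omega-\langle\omega\rangle)-H\omega$. Jensen's inequality for the probability measure $|\rho|\,dx/2\pi$ gives

$$\operatorname{Ent}\rho_++\operatorname{Ent}\rho_-=\langle|\rho|\log(2|\rho|)\rangle\le\log(2Z).$$

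Apply Lemma 6 to both terms of $Q$, with $\alpha^2+\beta^2=5$, and combine them by Cauchy–Schwarz. Together with (13), this gives

$$Q^2\le K\,G\log(2Z)\le K\,Q'\log(2Q'). \tag{14}$$

For the Hou–Luo model, $K=10$. For general $\chi$, the extra mass term is absorbed because $\log(2Z)\ge\log2$, and we may take $K=K(\chi)\ge10$.

**Step 3: the lifespan.** We claim that

$$Q'\ge\frac{Q^2}{K\log(2Q^2)}\qquad\text{whenever }|Q|\ge1. \tag{15}$$

If $Q'\ge Q^2$, this holds because $K\log2\ge1$. Otherwise $\log(2Q')\le\log(2Q^2)$, and it follows from (14).

The function $Q$ is strictly increasing. By (15), for $q\ge1$ each of the time intervals $\{Q\ge q\}$ and $\{Q\le-q\}$ has length at most

$$\int_q^\infty\frac{K\log(2r^2)}{r^2}\,dr=\frac{K(\log(2q^2)+2)}{q}. \tag{16}$$

By (13), the interval $\{|Q|\le q\}$ has length at most $2q$. Taking $q=7$ gives

$$T_+-T_-\le14+\tfrac27K(\log98+2)\le14+1.9K .$$

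For $K=10$ the last expression is $33$. Together with Theorem 2, this proves (b).

**Step 4: control up to blowup.** Let $\tau=T_+-t$. If $q=Q(t)\ge1$, then (16) gives $q\tau\le K(\log(2q^2)+2)$. The right side is at most $C\sqrt q$, so $q\le C\tau^{-2}$. Substituting this into the logarithm gives $Q(t)\le C\kappa(\tau)$. The same bound holds if $Q(t)<1$, because $\tau\le C_\chi$. In the same way, $-Q(s)\le C\kappa(s-T_-)$.

By (4) and (6), $N$ is locally Lipschitz and

$$|N'|\le\big\langle|\rho|\,(|\rho|+|H\rho|+B)\big\rangle\le2Z+G .$$

By (13), the left side of (c) is at most $3(Q(t)-Q(s))$. This proves (c). ∎

## 5. Proof of Theorem 2

Write $\langle f\rangle_I$ for the average over an interval $I$ (an arc, on $\mathbb T$). A weight $v$ is in $A_2$ if $\sup_I\langle v\rangle_I\langle v^{-1}\rangle_I<\infty$. We use two classical facts [15, Chapters IV–V].

**John–Nirenberg.** For $g\in\mathrm{BMO}$, we have $\langle|g-\langle g\rangle_I|^2\rangle_I\le C\|g\|_{\rm BMO}^2$. There is also an absolute $\delta>0$ such that $\|\log J\|_{\rm BMO}\le\delta$ implies $\langle J^2\rangle_I\langle J^{-2}\rangle_I\le C$ for all $I$. By Jensen's inequality, this in turn implies

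$$\langle J\rangle_I\langle J^{-1}\rangle_I\le C,\qquad \langle J^2\rangle_I\le C\langle J\rangle_I^2,\qquad \langle J^{-2}\rangle_I\le C\langle J\rangle_I^{-2}. \tag{17}$$

**Singular integrals.** A Calderón–Zygmund operator maps $L^\infty$ to BMO. It is bounded on $L^2(v\,dx)$ for $v\in A_2$, uniformly over weights with bounded $A_2$ constant.

The map $\omega\mapsto u_x$ is such an operator. Its multiplier is bounded. Off the origin its kernel is $\mathcal K(x)=-\int_0^\infty\chi(y)\partial_xP_y(x)\,dy$, where $P_y$ is the Poisson kernel. Hence $|\mathcal K|\le C|x|^{-1}$ and $|\mathcal K'|\le C|x|^{-2}$, with $|x|\le\pi$ in the periodic case.

Suppose that $T=T_+<\infty$ and $\int_0^T\|\omega\|_\infty dt<\infty$. Moving the initial time close to $T$, we may assume that this integral is at most $\varepsilon$, where $\varepsilon>0$ is as small as we wish.

**Step 1: the Jacobian is an $A_2$ weight.** This step is a short-time form of a known property of flows with $u_x\in\mathrm{BMO}$; compare [16].

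Suppose that $\|\log J\|_{\rm BMO}\le\delta$ at some time. Let $g\in\mathrm{BMO}$, $I'=X(I)$ and $c=\langle g\rangle_{I'}$. By Cauchy–Schwarz and (17),

$$\langle|g\circ X-c|\rangle_I^2\le\langle|g\circ X-c|^2J\rangle_I\,\langle J^{-1}\rangle_I=\langle|g-c|^2\rangle_{I'}\,\langle J\rangle_I\langle J^{-1}\rangle_I\le C\|g\|_{\rm BMO}^2 .$$

Now $\log J(t)=\int_0^tu_x\circ X\,ds$. So, as long as $\|\log J\|_{\rm BMO}\le\delta$ on $[0,t]$,

$$\|\log J(t)\|_{\rm BMO}\le C\int_0^t\|\omega\|_\infty\,ds\le C\varepsilon .$$

Choose $C\varepsilon<\delta$. By continuity, (17) holds on all of $[0,T)$. The weight $v=J\circ X^{-1}$ then satisfies

$$\langle v\rangle_{I'}\langle v^{-1}\rangle_{I'}=\langle J^2\rangle_I/\langle J\rangle_I^2\le C .$$

Put $\Omega=\omega\circ X$ and $V=u_x\circ X$. The weighted inequality, applied to $\omega_x$, gives

$$\|V_a\|_2^2=\int u_{xx}^2\,v\,dx\le C\int\omega_x^2\,v\,dx=C\|\Omega_a\|_2^2. \tag{18}$$

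**Step 2: two consequences.** From now on, constants may depend on the solution but not on $t$. Let $I_0=\mathbb T$ in the periodic case. On the line, let $I_0$ be a bounded interval containing the supports of $\omega_0$ and $\rho_0$. We claim that

$$\|J^{-1}\|_{L^2(I_0)}\le C,\qquad \|V\|_\infty\le C\|\Omega_a\|_2. \tag{19}$$

On $\mathbb T$, we have $\langle J\rangle=1$, and $V$ vanishes somewhere. So (19) follows from (17) and (18).

On $\mathbb R$, let $\ell=|X(I_0)|$. Since $\omega$ is supported in $X(I_0)$,

$$|\ell'|\le\ell^{1/2}\|H\omega\|_2\le\ell\,\|\omega\|_\infty .$$

Thus $\langle J\rangle_{I_0}$ is bounded below, and (17) gives the first bound. Since $v^{-1}\in A_2$ and $\Omega$ is supported in $I_0$, we also have $\|V\|_2\le C\|\Omega\|_2\le C\|\Omega_a\|_2$. With (18), this gives the second bound.

**Step 3: a linear integral inequality.** Differentiating $\Omega_t=\rho_0/J$ in $a$ gives

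$$\Omega_{at}=\frac{\rho_0'}{J}-\Omega_t\int_0^tV_a\,ds .$$

Integrate in time and exchange the order of integration:

$$\Omega_a(t)=\omega_0'+\rho_0'\int_0^t\frac{ds}{J(s)}-\int_0^t\big(\Omega(t)-\Omega(s)\big)V_a(s)\,ds. \tag{20}$$

For each $a$, the function $\Omega(a,\cdot)$ is monotone, because $\Omega_t$ has the sign of $\rho_0(a)$. Hence for $0\le s\le t$,

$$|\Omega(t)-\Omega(s)|\le|\Omega(t)-\Omega(0)|\le\|\omega(t)\|_\infty+\|\omega_0\|_\infty .$$

Let $Y(t)=\int_0^t\|\Omega_a\|_2\,ds$. Then (18)–(20) give

$$Y'\le C+C\big(1+\|\omega(t)\|_\infty\big)Y .$$

By Gronwall's inequality, $Y$ is bounded on $[0,T)$. By (19), $\int_0^T\|u_x\|_\infty dt<\infty$, which contradicts (7). ∎

## 6. The real line

### 6.1. The entropy inequality

Lemma 5 holds on $\mathbb R$ in the form

$$\int fB\,dx=2\int_0^\infty\!\!\int y\,f|\nabla\omega|^2\,dx\,dy,\qquad f\in C_c(\mathbb R). \tag{21}$$

When $\hat\omega\in C_c^\infty(\mathbb R\setminus\{0\})$, the proof is the same, with integrals in place of sums. The general case follows by density, since both sides are continuous quadratic forms in $\omega\in H^1$.

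To check this continuity, note that the right side is bounded by $\|f\|_\infty\|\omega\|_2^2$. For the left side, write

$$B(x)=-\frac1\pi\int\frac{u(x')-u(x)}{x'-x}\,\omega_x(x')\,dx' .$$

The difference quotient is an average of $H\omega$, so Hardy's inequality gives $|B(x)|\le\frac2\pi\|\omega\|_2\|\omega_x\|_2$.

As before, (21) implies $B\ge0$. The entropy inequality now needs a cutoff at large scales.

**Lemma 7.** Let $f\in C_c(\mathbb R)$ be a probability density with $\int f|x-x_*|\,dx\le L$ for some $x_*$. Put $Z=\int f^2$ and $G=\int fB$. Then $9\pi LZ\ge1$, and for real $\lambda$,

$$\Big|\int f(\lambda\omega-H\omega)\Big|\le\sqrt{1+\lambda^2}\,\Big(\sqrt{2G\log(9\pi LZ)}+\frac{2\|\omega\|_1}{\pi L}\Big).$$

*Proof.* Let $g=\lambda\omega-H\omega$. By Plancherel, $\int fg=2\iint y\,\nabla f\cdot\nabla g$. We split this integral at $y=L$.

The kernel $P_y(x)=y/(\pi(x^2+y^2))$ satisfies $|\nabla P_y|=P_y/y$. Thus $\int|\nabla f|\,dx\le1/y$ and $|\nabla\omega|\le\|\omega\|_1/(\pi y^2)$. By (8), the region $y>L$ contributes at most the second term in the claimed bound.

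For the region $y<L$, by Cauchy–Schwarz and (21) it suffices to show that

$$\int_0^L\!\!\int y\,\frac{|\nabla f|^2}{f}\,dx\,dy\le\log(9\pi LZ). \tag{22}$$

Let $\eta(y)=\int f(x,y)\log f(x,y)\,dx$. Locally uniformly in $y>0$, the extension $f$ is comparable to $(1+x^2)^{-1}$ and its derivatives are $O((1+x^2)^{-1})$. So $\eta''=\int|\nabla f|^2/f\,dx$. By Jensen's inequality and the semigroup property, $\eta$ is nonincreasing on $[0,\infty)$. Therefore

$$\int_\varepsilon^L(y-\varepsilon)\eta''\,dy=(L-\varepsilon)\eta'(L)-\eta(L)+\eta(\varepsilon)\le\eta(0)-\eta(L).$$

Jensen's inequality also gives $\eta(0)\le\log Z$.

The relative entropy of $f(\cdot,L)$ with respect to $P_L(\cdot-x_*)$ is nonnegative. Also, the Poisson extension of $\log|x+iL|$ is $\log|x+i(L+y)|$. Hence

$$\begin{aligned}-\eta(L)&\le-\int f(x,L)\log P_L(x-x_*)\,dx=\int f(x)\log\frac{\pi|x-x_*+2iL|^2}{L}\,dx\\&\le\log(\pi L)+2\int f(x)\log\Big(2+\frac{|x-x_*|}L\Big)dx\le\log(9\pi L).\end{aligned}$$

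Letting $\varepsilon\downarrow0$ proves (22), which also shows that $9\pi LZ\ge1$. ∎

### 6.2. Proof of Theorem 3

The reflection $(\omega(x),\theta(x))\mapsto(-\omega(-x),\theta(-x))$ preserves the system and the hypotheses. Using it and (3), we may assume that $f=\rho_+$ has integral $1$.

By (4), for $t\ge0$ both $\omega$ and $\rho$ are nonpositive to the left of $X(x_0,t)$ and nonnegative to its right. Since $H$ is antisymmetric, with kernel $1/(\pi(x-x'))$,

$$\int fH\rho=-\int\rho_+H\rho_-\le0,\qquad \int|\omega|H\omega=-2\int\omega_+H\omega_-\le0. \tag{23}$$

We have $\frac d{dt}\|\omega\|_1=\|\rho\|_1+\int|\omega|H\omega$, so

$$\|\omega(t)\|_1\le\|\omega_0\|_1+t\|\rho_0\|_1. \tag{24}$$

For $\lambda\ge1$, put $Q=\int f(\lambda\omega-H\omega)$, and let $Z,G$ be as in Lemma 7. By (5), (6) and (23),

$$Q'=\lambda Z-\int fH\rho+G\ge Z+G. \tag{25}$$

The quantity $\int f\omega$ is initially nonnegative and has derivative $Z>0$. After moving the initial time slightly forward, we can therefore fix $\lambda$ so that $Q(0)\ge1$. Constants below may depend on the data.

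We next bound the spread of $f$. The function $F(x)=\int_{-\infty}^xf$ is transported by the flow, and so is $\varphi=F(1-F)$. Put

$$S=\iint f(x)f(x')|x-x'|\,dx\,dx'=2\int\varphi\,dx .$$

Then $S'=2\int\varphi H\omega=-2\int\omega H\varphi$. Since $0\le\varphi\le1$ and $|\varphi_x|\le f$,

$$\|H\varphi\|_\infty^2\le\|\varphi\|_2\|\varphi_x\|_2\le(SZ)^{1/2}.$$

By (24), $S'\le C(1+t)(SZ)^{1/4}$. By (25), $\int_0^tZ\le Q(t)$. Hölder's inequality now gives $S^{3/4}\le C(1+t)^{7/4}Q^{1/4}$, and in particular $S\le C(1+t)^3Q$.

At each time, some $x_*$ satisfies $\int f|x-x_*|\le S$. Apply Lemma 7 with $L=C_1(1+t)^3Q$. For large $C_1$ we have $L\ge S$, and the term containing $\|\omega\|_1$ is at most $Q/2$. Thus

$$Q^2\le C\,Q'\log\big(9\pi C_1(1+t)^3QQ'\big).$$

Consequently, either $Q'\ge Q^2$ or $Q'\ge cQ^2/\log(C(1+t)Q)$. Since $Q\ge1$, both cases give

$$Q'\ge\frac{c\,Q^{3/2}}{\log(2+t)} .$$

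Integrating, $c\int_0^{T_+}dt/\log(2+t)\le2$. Hence $T_+<\infty$. ∎

### 6.3. Proof of Theorem 4

By uniqueness, $\omega$ stays odd and $\theta$ stays even. The hypotheses of Theorem 3 hold with $x_0=0$, and $f=\rho_+$ has integral $1$. So (23)–(25) apply. For $x>0$ and $t\ge0$,

$$u(x)=-\frac1\pi\int_0^\infty\omega(x')\log\frac{x+x'}{|x-x'|}\,dx'\le0. \tag{26}$$

Put $L=d+1\ge4$ and $b(t)=X(d,t)>0$. Then $f$ and $\omega_+$ are supported in $[b(t),L]$, and $\omega=\theta=0$ on $[-b(t),b(t)]$.

**Step 1: the lifespan.** Let $E=\int f\log f$. By (4), $E'=-\int fH\omega$, so $E'(0)=0$. By (6) and (23),

$$E''=G-\int fH\rho\ge0 .$$

Also $E(0)\ge0$, because initially $f$ is a probability density on an interval of length $1$. Hence $Z\ge e^E\ge1$ for $t\ge0$.

Take $\lambda=1$. Then $Q(0)=0$ and $Q'\ge1$, so (24) gives $\|\omega\|_1\le2t\le2Q$. Lemma 7 with $x_*=0$ yields

$$Q\le2\sqrt{G\log(9\pi LZ)}+\frac{4\sqrt2}{\pi L}\,Q .$$

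The last coefficient is less than $\frac12$. Thus $Q^2\le16Q'\log(9\pi LQ')$. As in (15), it follows that $Q'\ge Q^2/(16\log(9\pi LQ^2))$ when $Q\ge1$. Using $Q$ as the variable of integration,

$$\int_0^{T_+}(Q')^{1/4}dt\le1+\int_1^\infty\Big(\frac{16\log(9\pi Lq^2)}{q^2}\Big)^{3/4}dq\le C\log L .$$

Since $1\le Z\le Q'$, we conclude that

$$T_++\int_0^{T_+}\log Z\,dt\le C\log L. \tag{27}$$

**Step 2: the temperature controls the vorticity.** For $x\ge0$, let $W(x,t)=\int_0^x\omega$. Integrating (1) gives

$$D_tW=\theta+\int_0^x\omega H\omega .$$

Split $\omega$ inside $H$ into its parts on $(-\infty,0)$, $[0,x]$ and $(x,\infty)$. The middle part contributes zero by antisymmetry. The Hilbert transforms of the other two parts are nonpositive on $(0,x)$. Hence $D_tW\le\theta$. Since $\theta$ is constant along trajectories,

$$\int_0^x\omega\le t\,\theta(x,t)=t\int_0^xf. \tag{28}$$

**Step 3: the edge moves only a short distance.** The function $k(x)=\log\frac{2L}{x-b}$ is positive and decreasing on $(b,L]$. By (26), and then (28) with an integration by parts,

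$$-b'\le\frac1\pi\int_b^L\omega k\le\frac t\pi\int_b^Lfk .$$

By Jensen and Cauchy–Schwarz,

$$\int_b^Lfk\le4\log\int_b^Lf\Big(\frac{2L}{x-b}\Big)^{1/4}dx\le2\log(2\sqrt2\,LZ).$$

With (27), this gives

$$d-b(t)\le\frac{2T_+}{\pi}\int_0^{T_+}\log(3LZ)\,dt\le C\log^3d .$$

For large $d$ we therefore have $b(t)\ge d/2$ throughout. Since $\|\omega\|_1\le2T_+$, differentiating (26) shows that all spatial derivatives of $u$ stay bounded on $|x|\le d/4$. ∎
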